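\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}

\title[Arithmetic monodromy in large genus]{On the arithmeticity of the Kontsevich-Zorich monodromy of origamis of large genus}
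\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Aougab, Friedman-Brown, Jeffreys and Ma showed that certain minimal $[1,1]$-origamis of genus at most six have Zariski dense Kontsevich-Zorich monodromy, and conjectured that their families behave in the same way in every genus.

We prove that, as the genus $g$ grows, almost every minimal $[1,1]$-origami in $\calH(2g-2)$ has monodromy that is not only Zariski dense but of finite index in the integral symplectic group. The proportion of exceptions decays faster than any power of $g$. We prove the same for all single-cylinder origamis with $n$ squares, and we show that the origami given by a uniformly random pair of permutations has arithmetic monodromy with probability tending to one. This decides, in large genus, whether the monodromy of a typical origami is arithmetic or thin.
\end{abstract}

\maketitle

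\section{Introduction}\label{sec:intro}

An \emph{origami} with $n$ squares is a connected surface $X$ glued from $n$ unit squares by translations. It is described by a transitive pair $(\sigma,\tau)$ of elements of $\Sym_n$, which send each square to its right and upper neighbours. If $\sigma$ is an $n$-cycle then $X$ has a single horizontal cylinder. If $\sigma$, $\tau$ and $[\sigma,\tau]$ are all $n$-cycles then $n=2g-1$, the origami lies in the minimal stratum $\calH(2g-2)$, and it is called a \emph{minimal $[1,1]$-origami}. These correspond to the coherent minimally intersecting filling pairs of curves in genus $g$, see \cite{AMN}.

The affine group of $X$ acts on the lattice $H_1^{(0)}(X,\Z)$ of homology classes with zero holonomy, which has rank $2g-2$. Its image $\Gamma(X)$ is the \emph{Kontsevich-Zorich monodromy group}. We say that $\Gamma(X)$ is \emph{arithmetic} if it has finite index in $\Sp(H_1^{(0)}(X,\Z))$. Its Zariski closure is then $\Sp(2g-2,\R)$. A Zariski dense subgroup of infinite index is called \emph{thin}. The following question goes back to Sarnak \cite{Sar}, and is discussed in this form by Kany-Matheus \cite{KM}.

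\begin{question}\label{q:main}
Is the Kontsevich-Zorich monodromy of a typical origami arithmetic or thin?
\end{question}

M\"oller observed that the monodromy is always arithmetic in genus two \cite[Appendix B]{B+}. Hubert-Matheus \cite{HM} found an arithmetic example in genus three. Infinite families were then found in genus three by Bonnafoux et al.\ \cite{B+}, and in genus four, five and six by Kany-Matheus \cite{KM}. See also Gong-Sanchez \cite{GS}. We know of no example in the literature with genus above six.

Even Zariski density is difficult when the genus varies. The results of Eskin-Filip-Wright \cite{EFW} concern origamis with many squares in a fixed stratum, whereas a minimal origami has as few squares as its stratum allows. Aougab, Friedman-Brown, Jeffreys and Ma \cite{AFJM} verified by computer that the non-symmetric origamis in their families of minimal $[1,1]$-origamis have Zariski closure $\Sp(2g-2,\R)$ for $g=4,5,6$, and conjectured that this continues. We prove a stronger conclusion for almost every minimal $[1,1]$-origami.

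\begin{theorem}\label{thm:minimal}
For every $A>0$, all but a proportion $O(g^{-A})$ of the minimal $[1,1]$-origamis in $\calH(2g-2)$ have arithmetic Kontsevich-Zorich monodromy.
\end{theorem}

This is a consequence of the following answer to Question~\ref{q:main}.

\begin{theorem}\label{thm:main}
Let $X=(\sigma,\tau)$, with $\tau$ uniformly distributed in $\Sym_n$.
\begin{enumerate}
\item If $\sigma$ is an $n$-cycle then, for every $A>0$, the group $\Gamma(X)$ is arithmetic with probability $1-O(n^{-A})$.
\item If $\sigma$ is uniform and independent of $\tau$, then $X$ is connected and $\Gamma(X)$ is arithmetic with probability $1-O(n^{-1/2})$.
\end{enumerate}
\end{theorem}

The error term in (1) allows us to condition on any event whose probability is at least a fixed negative power of $n$. For example, we may require that $X$ is a minimal origami. By Eskin-Matheus \cite{EM}, Zariski density implies simplicity of the Lyapunov spectrum, so we also obtain the following.

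\begin{corollary}
Outside of the exceptional sets of Theorems~\ref{thm:minimal} and~\ref{thm:main}, the Lyapunov exponents of the Kontsevich-Zorich cocycle satisfy $1=\lambda_1>\lambda_2>\dots>\lambda_g>0$.
\end{corollary}

The explicit families of \cite{AMN,AFJM} have at most $g!$ members, far too few to be seen by Theorem~\ref{thm:minimal}. The conjecture of \cite{AFJM} for those particular families remains open.

\subsection{Sketch of the proof of Theorem~\ref{thm:main}}

As in \cite{HM,B+,KM}, we finish with the criterion of Singh-Venkataramana \cite{SV}. Those papers apply it to explicit Dehn multitwists that act as transvections. This is not possible for a minimal $[1,1]$-origami, since every rational direction has an odd number of cylinders. We work with commutators of multitwists instead, and we find the required directions by probabilistic means.

First, we show that the orbit of a typical origami contains origamis whose horizontal cylinders have nearly equal and pairwise coprime lengths. Such cylinders can be twisted independently by $\SL(2,\Z)$, a device familiar from Hubert-Leli\`evre \cite{HL} and McMullen \cite{McM}. If there is also a cylinder of length one, this freedom proves that the monodromy is irreducible.

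Next, we consider directions made up of one long cylinder and one or two short cylinders, each short one crossing every horizontal cylinder once. The homology class of a short cylinder is then very nearly orthogonal to all of the horizontal core curves. A pigeonhole argument gives two such directions whose short cylinders have an integer intersection number of size $o(1)$ in $H_1^{(0)}$. This number is therefore zero, and the resulting relation produces a Heisenberg subgroup of $\Gamma(X)$.

\subsection{Outline of the paper}

In Section~\ref{sec:prelim}, we fix notation and prove a criterion for arithmeticity. Section~\ref{sec:perm} contains three estimates for random permutations. In Section~\ref{sec:balanced}, we use them to find special directions. We prove irreducibility in Section~\ref{sec:irr} and complete the proof of Theorem~\ref{thm:main} in Section~\ref{sec:arith}. In Section~\ref{sec:count}, we deduce Theorem~\ref{thm:minimal} and state some open questions.

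\section{Preliminaries}\label{sec:prelim}

Here we recall the action of multitwists on homology and give the criterion that we will verify.

\subsection{Origamis and multitwists}

Permutations are multiplied right to left. A set of pairs $(\sigma,\tau)$ is \emph{invariant} if it is preserved by $(\sigma,\tau)\mapsto(\sigma,\sigma\tau)$ and $(\sigma,\tau)\mapsto(\tau,\sigma)$. These moves are induced by elements of $\GL(2,\Z)$, so they preserve $\Gamma=\Gamma(X)$ up to isomorphisms of homology that preserve the intersection form up to sign.

Write $H=H_1^{(0)}(X,\Q)$, and let $\gamma\mapsto\bar\gamma$ be the projection to $H$ along the tautological plane. Then
\begin{equation}\label{eq:pair}
\ip{\bar\gamma}{\bar\gamma'}=\ip{\gamma}{\gamma'}-\tfrac1n\det(\operatorname{hol}\gamma,\operatorname{hol}\gamma').
\end{equation}

Let $C_j$ be the cycles of $\sigma$, with lengths $a_j$ and core curves $\eta_j$. We refer to the $C_j$ as cylinders. For $k\in\Z$, each cycle $B$ of $\sigma^k\tau$ gives a closed geodesic $\gamma_B$ of holonomy $|B|(k,1)$, which passes through the midpoints of the top sides of the squares in $B$. We have $\sum_j\bar\eta_j=0=\sum_B\bar\gamma_B$ and
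\begin{equation}\label{eq:cross}
\ip{\bar\eta_j}{\bar\gamma_B}=|B\cap C_j|-a_j|B|/n.
\end{equation}
Define nilpotent endomorphisms of $H$ by
\[
N(y)=\sum_j\frac{\ip{y}{\bar\eta_j}}{a_j}\,\bar\eta_j,\qquad N_k(y)=\sum_B\frac{\ip{y}{\bar\gamma_B}}{|B|}\,\bar\gamma_B .
\]
The affine multitwists in the directions $(1,0)$ and $(k,1)$ show that $\Gamma$ contains $I+\ord(\sigma)N$ and $I+\ord(\sigma^k\tau)N_k$. Hence $N$ and the $N_k$ lie in the Lie algebra $\mathfrak g$ of the Zariski closure of $\Gamma$.

\subsection{A criterion for arithmeticity}

For $u\in H$ and $\lambda\in\Q$, write $T_u^\lambda(y)=y+\lambda\ip yu u$. We will use the following two results.

\begin{theorem}[{\cite[Theorem 1.5]{Katz}}]\label{thm:katz}
An irreducible Lie subalgebra of $\mathfrak{sp}(2d,\C)$ that contains an element of rank one is all of $\mathfrak{sp}(2d,\C)$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2]{SV}}]\label{thm:SV}
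Let $\Gamma$ be a Zariski dense subgroup of the integral symplectic group of a non-degenerate integral alternating form. Suppose that $\Gamma$ contains transvections along three vectors that span a three-dimensional non-isotropic subspace $W$. Suppose also that their restrictions to $W$ generate a group containing a non-trivial element of the unipotent radical of $\Sp(W)$. Then $\Gamma$ has finite index.
\end{theorem}

Consider the following properties of an origami. Each of them defines an invariant set.
\begin{itemize}
\item[(I)] The Lie algebra $\mathfrak g$ acts irreducibly on $H\otimes\C$.
\item[(H)] There are $u\neq u'$ and $e$ in $H$, and $\lambda\in\Q^*$, such that $\ip u{u'}=0$ and $\ip ue=\ip{u'}e\neq0$, and such that $\Gamma$ contains
\[
h=T_{u+e}^{\lambda}T_u^{-\lambda}\qquad\text{and}\qquad h'=T_{u'+e}^{\lambda}T_{u'}^{-\lambda}.
\]
\end{itemize}

\begin{lemma}\label{lem:criterion}
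If \textup{(I)} and \textup{(H)} hold then $\Gamma$ is arithmetic.
\end{lemma}

\begin{proof}
The vector $r=u'-u$ is orthogonal to the symplectic plane $P$ spanned by $u$ and $e$. For $w\in P$, let $E_w(y)=y+\ip yr w+\ip yw r$. These maps are symplectic, commute with the $T_r^b$, and satisfy
\[
E_wE_{w'}=E_{w+w'}T_r^{\ip{w'}{w}},\qquad hE_wh^{-1}=E_{hw}.
\]
The trace of $h$ on $P$ is the integer $2+\lambda^2\ip ue^2>2$, so $h$ has no eigenvector in $P$.

Put $w_0=e/\ip ue$. Then $E_{w_0}$ fixes $e$ and sends $u$ to $u'$, so $h'=E_{w_0}hE_{w_0}^{-1}$. Therefore $z=h'h^{-1}\in\Gamma$ has the form $E_wT_r^{b_0}$ with $w=w_0-hw_0\neq0$. Since $\ip{w}{hw}\neq0$, the commutator of $z$ and $hzh^{-1}$ is a non-trivial transvection $T_r^b$. By (I) and Theorem~\ref{thm:katz}, $\Gamma$ is Zariski dense.

Choose $r_1\in\Gamma r$ with $\ip{r_1}r\neq0$, and put $r_2=z^kT_r^{jb}r_1$. We have
\[
\ip{r_1}{r_2}=2k\ip{r_1}r\ip{r_1}w+(kb_0+jb)\ip{r_1}r^2,
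\]
which vanishes for suitable integers $j$ and $k\neq0$. The vector $r_2-r_1$ is non-zero and orthogonal to $r$, so $r_1$ and $r_2$ are independent. Choose $r_3\in\Gamma r$ orthogonal to neither of them. The group $\Gamma$ contains transvections along all three $r_i$. Their span $W$ has a one-dimensional radical, modulo which $r_1$ and $r_2$ are proportional. So some product of non-zero powers of the first two transvections is trivial modulo the radical. This product moves $r_3$, and Theorem~\ref{thm:SV} applies.
\end{proof}

The last step, from two orthogonal transvections to arithmeticity, is also used by Bajpai-Dona-Nitsche \cite{BDN}.

\section{Translates of a random permutation}\label{sec:perm}

In this section, $\tau$ is uniform in $\Sym_n$, and we study the cycles of $g\tau$ as $g$ varies in a fixed family. For a probability measure $\nu$ on $\Sym_n$ and a function $f$, write
\[
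f^\nu(\tau)=\sum_g\nu(g)f(g\tau).
\]
The mean of $f^\nu$ is the mean of $f$. A probability is \emph{negligible} if it is $O(n^{-A})$ for every $A$.

We record two elementary facts. The expectation of $2^{\#\text{cycles}}$ is $n+1$, so the probability of having more than $\log^2n$ cycles is negligible. Secondly, let $p_m$ be the probability that an element of $\Sym_m$ has no cycle of length at most $d$. For $m>d$ we have $mp_m=1+\sum_{d<j<m-d}p_j$, and so by induction
\begin{equation}\label{eq:noshort}
p_m\geq 1/(2d+1).
\end{equation}

\subsection{Short cycles}

\begin{lemma}\label{lem:short}
Let $f:\Sym_n\to[0,1]$ depend only on the set of cycles of length at most $d$. Suppose that $\nu\{g:g(y)=x\}\leq1/a(x)$ for all $x,y$, where $0<a(x)\leq n$. Then, for every integer $p\geq 2$,
\[
\|f^\nu-\EE f\|_p\leq C_p\,d^2\Big(\sum_xa(x)^{-2}\Big)^{1/2}\qquad\text{and}\qquad \operatorname{Var}f^\nu\leq \frac{Cd^3}{n}\sum_x\frac1{a(x)}.
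\]
\end{lemma}

\begin{proof}
Let $\psi_x(\tau)$ be the $\nu$-measure of the set of $g$ for which $x$ lies on a cycle of $g\tau$ of length at most $d$. Its mean is at most $d/n$. To estimate $\EE\psi_x^p$, choose $g_1,\dots,g_p$ independently, and for each $i$ in turn follow $x$ backwards under $g_i\tau$ for at most $d$ steps. We reveal values of $\tau^{-1}$ as they are needed.

Let $R$ be the set of points at which $\tau^{-1}$ is known before the $i$th exploration, so $|R|\leq pd$. The probability that $g_i^{-1}(x)\in R$ is at most $pd/a(x)$. Otherwise, we can only return to $x$ if one of the newly revealed values lies in $\{x\}\cup g_i(R)$, which has probability $O_p(d^2/n)$. So, given the past, each exploration closes up with probability $O_p(d^2/a(x))$. Hence
\[
\|\psi_x\|_p\leq C_pd^2/a(x)\qquad\text{and}\qquad\|\psi_x\|_2^2\leq Cd^3/(n\,a(x)).
\]

Order the points $x_1,\dots,x_n$ so that $a(x_t)$ is non-decreasing, and reveal the $\tau(x_t)$ in this order. The $t$th martingale difference of $f^\nu$ is a conditional expectation of $f^\nu(\tau)-f^\nu(\tau')$, where $\tau'=\tau\circ(x_t,x_J)$ and $J$ is uniform in $\{t,\dots,n\}$. This difference is at most the sum of $\psi_{x_t}$ and $\psi_{x_J}$, evaluated at $\tau$ and at $\tau'$. So its norms obey the two bounds above with $x=x_t$. The lemma follows from Burkholder's inequality $\|\sum_t\Delta_t\|_p\leq C_p(\sum_t\|\Delta_t\|_p^2)^{1/2}$ for martingale differences.
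\end{proof}

\subsection{Long cycles}

Let $\calF_d$ be the $\sigma$-algebra on $\Sym_n$ generated by the sign and by the numbers of cycles of each length at most $d$.

\begin{lemma}\label{lem:long}
Let $f:\Sym_n\to[0,1]$ be a class function, let $d=o(n)$, and let $f_0=\EE(f\mid\calF_d)$. Let $\theta$ be the probability that two independent $\nu$-random permutations differ at fewer than $m$ points. Then, for an absolute constant $b>0$ and large $n$,
\[
\EE\big(f^\nu-f_0^\nu\big)^2\leq\theta+e^{-bdm/n}.
\]
\end{lemma}

\begin{proof}
Expand $f-f_0=\sum c_\lambda\chi_\lambda$ in irreducible characters, so that $\sum c_\lambda^2\leq1$. If the first row of $\lambda$ has at least $n-d$ boxes then $\chi_\lambda$ is a polynomial in the numbers of cycles of length at most $d$. The same holds for the first column, after multiplying by the sign. In both cases $c_\lambda=0$.

By orthogonality, the left-hand side is the average over independent $g,g'$ of $\sum c_\lambda^2\chi_\lambda(g'g^{-1})/\chi_\lambda(1)$. Roichman \cite{Roi} proved that there are absolute constants $b>0$ and $q<1$ with
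\[
|\chi_\lambda(\pi)|/\chi_\lambda(1)\leq\max(\lambda_1/n,\lambda_1'/n,q)^{b|\operatorname{supp}\pi|}.
\]
For the $\lambda$ that occur, the maximum is at most $1-d/n$.
\end{proof}

\subsection{An upper bound}

\begin{lemma}\label{lem:upper}
Fix $c,\delta>0$. Let $\mathcal G\subset\Sym_n$ be a set in which any two elements differ at $cn$ or more points. Except with negligible probability, uniformly in $\mathcal G$, the number of $g\in\mathcal G$ for which $g\tau$ is an $n$-cycle is at most $n^\delta(|\mathcal G|/n+1)$.
\end{lemma}

\begin{proof}
Fix $j$ and distinct $g_1,\dots,g_j\in\mathcal G$. We claim that all of the $g_i\tau$ are $n$-cycles with probability $O(n^{1-j})$. The $j$th factorial moment of the count is then $O(n(|\mathcal G|/n)^j)$, and the lemma follows since $j$ is arbitrary.

Reveal the values of $\tau$ in a fixed order, and index time by the number $t$ of points that remain. For a remaining point $x$, let $\phi_i(x)$ be the unique unused value of $\tau(x)$ that would close a cycle of $g_i\tau$. Each $\phi_i$ is a bijection from remaining points to unused values, and initially $\phi_i=g_i^{-1}$. When we reveal $\tau(x)=y\neq\phi_i(x)$, the point $\phi_i^{-1}(y)$ receives the new value $\phi_i(x)$, and no other value changes.

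Fix $i\neq l$. Let $Z_t=t\rho_t$ be the number of points where $\phi_i$ and $\phi_l$ agree, so $\rho_n\leq1-c$. Let $\xi_t\in\{0,1\}$ record whether they agree at the next point $x$. If they do, then $Z$ decreases by one. If they do not, then $Z$ decreases by one for $Z_t$ values of $y$, and it increases, by at most two, for at most two values of $y$. Therefore
\[
\EE(\rho_{t-1}-\rho_t\mid\text{past})\leq-\frac{\xi_t(1-\rho_t)}{t-1}+O(t^{-2}),\qquad|\rho_{t-1}-\rho_t|=O(1/t).
\]
Put $t_0=\lceil n^{1/j}\rceil$. By Azuma's inequality, except with negligible probability, for all $t\geq t_0$ we have
\[
\rho_t+\sum_{t'>t}\frac{\xi_{t'}(1-\rho_{t'})}{t'-1}\leq1-\frac c2.
\]
It follows that $1-\rho_t\geq c/2$ throughout, and hence that $\sum_{t>t_0}\xi_t/t\leq2/c$.

Let $D_t$ be the number of distinct values among $\phi_1(x),\dots,\phi_j(x)$. Applying the above to every pair gives
\[
\prod_{t>t_0}(1-D_t/t)=O\big((t_0/n)^j\big)=O(n^{1-j}),
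\]
again except with negligible probability. The indicator that no cycle has yet closed, divided by the corresponding partial product, is a martingale of mean one. The claim follows.
\end{proof}

\section{Balanced directions}\label{sec:balanced}

From now on, $s\geq10^4$ is a fixed integer, constants may depend on $s$, and $n$ is large. We say that $\sigma\in\Sym_n$ is \emph{$s$-balanced} if it has $s$ cycles, whose lengths are pairwise coprime and satisfy
\[
0<|a_i-n/s|\leq n^{1/100}.
\]
The powers of $\sigma$ then rotate its cycles independently. We say that $\sigma$ is \emph{pointed $s$-balanced} if it has one fixed point and is $s$-balanced on the other $n-1$ points.

Such permutations exist. Choose odd $a_1,\dots,a_{s-2}$ in the interval $[n/s+1,\,n/s+n^{1/100}/4s]$, each coprime to the previous ones, and put $m=n-a_1-\dots-a_{s-2}$. Then choose an odd $a_{s-1}$ in the same interval such that $a_{s-1}(m-a_{s-1})$ is divisible by no odd prime factor of $ma_1\cdots a_{s-2}$, and put $a_s=m-a_{s-1}$. Each choice excludes at most two residues modulo each odd prime factor of an integer of size $n^{O(1)}$. It is possible by inclusion-exclusion, which has $n^{o(1)}$ terms and main term $n^{1/100-o(1)}$.

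\subsection{Reduction to the balanced case}

Let $\calS$ be the union of one $s$-balanced and one $(s+1)$-balanced conjugacy class, or the analogous union of two pointed classes. Thus $\calS$ contains permutations of both signs. Each of its classes has density at least $n^{-s-1}$ and at most $Cn^{-s}$.

\begin{proposition}\label{prop:reduce}
Let $\calB$ be an invariant set and let $(\sigma,\tau)$ be a uniformly random pair. Then
\begin{align*}
\PP(\calB\mid\sigma\text{ is an $n$-cycle})&\leq Cn^6\,\PP(\calB\mid\sigma\in\calS)+Cn^{-s},\\
\PP(\calB)&\leq Cn^6\,\PP(\calB\mid\sigma\in\calS)+Cn^{-1/2}.
\end{align*}
\end{proposition}

\begin{proof}
For $\calC\subset\Sym_n$, put $\beta(\calC)=\PP(\calB\text{ and }\sigma\in\calC)$. Suppose that, for each $\sigma\in\calC$, with probability at least $1-\varepsilon$ a proportion at least $\rho$ of the permutations $\sigma^k\tau$ lie in $\calC'$. Since $(\sigma^k\tau,\sigma)$ is a uniformly random pair for each $k$, invariance gives
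\begin{equation}\label{eq:transfer}
\beta(\calC)\leq\varepsilon\,\PP(\sigma\in\calC)+\beta(\calC')/\rho.
\end{equation}
We apply this three times, with $\nu$ uniform on the powers of $\sigma$. In Lemma~\ref{lem:short} we take $a(x)$ to be the length of the cycle of $\sigma$ through $x$. At a negligible cost, we assume throughout that $\sigma$ has at most $\log^2n$ cycles. Put $K=100s$.

\emph{Step 1.} Let $\calC_1$ consist of the permutations with no cycle of length at most $n^{1/40}$, and with $K$ cycles of distinct prime lengths at most $d=n^{1/20}$. The sum of $1/p$ over the primes in $(n^{1/40},d]$ tends to $\log 2$. By \eqref{eq:noshort}, $\calC_1$ therefore has density at least $c/d$.

Apply Lemma~\ref{lem:short} to the indicator of $\calC_1$. If $\sigma$ is an $n$-cycle, the deviation is $O_p(n^{-2/5})$ in every $L^p$. So \eqref{eq:transfer} holds with $\calC'=\calC_1$, $\rho=1/n$ and negligible $\varepsilon$. For general $\sigma$, the variance bound gives the same with $\varepsilon=O(d^5n^{-1}\log^2n)=O(n^{-1/2})$.

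\emph{Step 2.} Let $\calC_2$ consist of the permutations with no cycle of length at most $d_0=n^{1/400}$, and with $K$ cycles of distinct prime lengths in $[n/8K,n/4K]$. Let $f$ be its indicator, let $d=n^{0.99}$, and let $\sigma\in\calC_1$.

Consider a permutation with no cycle of length at most $d_0$ and with at most $\log^2n$ cycles. Its cycles of length at most $d$ cover fewer than $n/2$ points. So the other points can be divided into $K$ cycles of the required prime lengths, together with one or two longer cycles according to the sign. Counting these configurations shows that $\EE(f\mid\calF_d)\geq cn^{-1}(\log n)^{-K}$ at this permutation.

Apply Lemma~\ref{lem:short} to the event of having no cycle of length at most $d_0$. The deviation is $O_p(n^{-3/400}\log n)$, while the mean is at least $n^{-1/400}/3$. By Markov's inequality, the powers for which $\sigma^k\tau$ has more than $\log^2n$ cycles can be ignored. So $\EE(f\mid\calF_d)^\nu\geq n^{-1.1}$ except with negligible probability.

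Now $\sigma$ has order at least $n^{K/40}$, and its non-trivial powers move more than $n^{1/40}$ points. By Lemma~\ref{lem:long} and Chebyshev's inequality, \eqref{eq:transfer} holds for $\calC_1$ and $\calC_2$ with $\rho=n^{-2}$ and $\varepsilon=O(n^{4-K/40})$.

\emph{Step 3.} Let $f$ be the indicator of $\calS$, let $d=\log^2n$, and let $\sigma\in\calC_2$. Consider the event that there is no cycle of length at most $d$ or, in the pointed case, that the only such cycle is one fixed point. On this event $\EE(f\mid\calF_d)\geq n^{-s-1}$. By Lemma~\ref{lem:short}, except with negligible probability, the event holds for a proportion at least $1/5d$ of the $\sigma^k\tau$.

A random power of $\sigma$ moves fewer than $n/8K$ points with probability $O(n^{-K})$. By Lemma~\ref{lem:long}, \eqref{eq:transfer} holds for $\calC_2$ and $\calS$ with $\rho=n^{-s-2}$ and $\varepsilon=O(n^{2s+4-K})$.

Finally, $\beta(\calS)\leq Cn^{-s}\,\PP(\calB\mid\sigma\in\calS)$ and the $n$-cycles have density $1/n$. Combining the three steps gives the result.
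\end{proof}

\subsection{Prescribing the cylinders in a second direction}\label{subsec:prescribe}

Fix an $s$-balanced $\sigma$, of order $M=a_1\cdots a_s\asymp n^s$, and let $\tau$ be uniform. Let $\mathcal K$ be the set of the $M$ even integers in $[0,2M)$. For $k\in\mathcal K$, the sign of $\sigma^k\tau$ is that of $\tau$. Fix a set $Y$ containing exactly $\lfloor a_i/100s\rfloor$ squares of each $C_i$.

The \emph{itinerary} of a cycle is the cyclic sequence of cylinders containing its points. Fix $q\in\{0,1,2\}$, and fix an itinerary that is either $(C_i)$ for some $i$, or $(C_1,\dots,C_s)$. We call $k\in\mathcal K$ a \emph{candidate} if $\sigma^k\tau$ has exactly $q$ cycles contained in $Y$, and all of them have the given itinerary. This depends only on $\tau|_Y$. We call a candidate \emph{successful} if $\sigma^k\tau$ has exactly one further cycle.

Condition on $\tau|_Y$. The restriction $\tau_0$ of $\tau$ to the complement $Y^c$ is a uniformly random bijection onto $\tau(Y)^c$. The first return map of $\sigma^k\tau$ to $Y^c$ is $g_k\tau_0$, where $g_k:\tau(Y)^c\to Y^c$ is a bijection determined by $\tau|_Y$. A candidate is successful if and only if $g_k\tau_0$ is a single cycle. We have $g_k(z)=\sigma^k(z)$ unless $\sigma^k(z)\in Y$. Since $|Y|\leq n/100s$, it follows that
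\begin{equation}\label{eq:far}
\text{$g_k$ and $g_l$ differ at $n/2s$ or more points whenever $\sigma^k\neq\sigma^l$.}
\end{equation}
After identifying $\tau(Y)^c$ with $Y^c$, we can apply Lemmas~\ref{lem:long} and~\ref{lem:upper} to any family of the $g_k$ that is determined by $\tau|_Y$.

\begin{proposition}\label{prop:prescribe}
With probability $1-O(n^{5-s})$ the following holds. If $\tau$ has the sign of a permutation with $q+1$ cycles, then there are at least $M/(n\log^5n)$ successful candidates.
\end{proposition}

\begin{proof}
Put $d=\log^4n$. Consider the event that a permutation has exactly $q$ cycles of length at most $d$, all contained in $Y$ and with the given itinerary. By \eqref{eq:noshort}, it has probability at least $c/d$. By Lemma~\ref{lem:short}, with $a(x)=n/4s$, it holds for $\sigma^k\tau$ for at least $cM/2d$ values of $k\in\mathcal K$, except with negligible probability.

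By a union bound, we may also assume that no $\sigma^k\tau$ has a path of $\log^2n$ distinct points inside $Y$. Each of the above values of $k$ is then a candidate, and $g_k\tau_0$ has no cycle of length at most $d'=\frac12\log^2n$.

Condition on $\tau|_Y$, and let $\nu$ be the distribution of $g_k$ for a uniformly random candidate $k$. Let $f$ be the indicator of the single cycles on $Y^c$. For a permutation of the correct sign with no cycle of length at most $d'$, we have $\EE(f\mid\calF_{d'})\geq1/n$. By \eqref{eq:far}, Lemma~\ref{lem:long} applies with $m=n/2s$ and $\theta=O(d/M)$. So $f^\nu$ and $\EE(f\mid\calF_{d'})^\nu$ differ by at most $n^{-2}$, except with probability $O(n^4d/M)$. This leaves at least $cM/(2dn)-M/n^2$ successful candidates.
\end{proof}

\section{Irreducibility}\label{sec:irr}

In this section, we prove the following.

\begin{proposition}\label{prop:irr}
Let $\sigma$ be pointed $s$-balanced and let $\tau$ be uniform. With probability $1-O(n^{5-s})$, the pair $(\sigma,\tau)$ is either disconnected or satisfies \textup{(I)}.
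\end{proposition}

Let $C_0=\{p\}$ be the cylinder of length one. We may assume that $\tau(p)\neq p$. Put $e=\tau^{-1}(p)$, and let $\tau_1$ be obtained by deleting $p$ from its cycle in $\tau$. Given $e$, it is a uniform permutation of the other $n-1$ squares.

Let $\mathcal D$ be the directed graph with vertices $C_1,\dots,C_s$ and with an edge $x$, for each square $x\neq p$, from the cylinder containing $x$ to the cylinder containing $\tau_1(x)$. The surface minus the vertices of the squares retracts onto the graph dual to the tiling. Collapsing the horizontal edges of that graph shows that the cycle space of $\mathcal D$ surjects onto $H_1(X,\C)/\langle\eta_0,\dots,\eta_s\rangle$. Let $B_k$ be the cycle of $\sigma^k\tau$ through $p$. Its class is the image of the cycle of $\sigma^k\tau_1$ through $e$.

\begin{lemma}\label{lem:span}
Except with negligible probability, the classes $\eta_j$ and $\gamma_{B_k}$, $k\in\Z$, span $H_1(X,\C)$.
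\end{lemma}

\begin{proof}
A \emph{twist} of $C_i$ is a residue $t$ modulo $a_i$. It matches each incoming edge $x$ with the outgoing edge $\sigma^t\tau_1(x)$. We call each of these two edges the \emph{continuation} of the other, and we call the other endpoint of a continuation its \emph{far end}. The twists of different cylinders can be chosen independently.

By Azuma's inequality and a union bound, we may assume the following. For all $i$ and $j$, there are between $n/2s^2$ and $2n/s^2$ edges from $C_i$ to $C_j$. Moreover, the continuations of two distinct half-edges at $C_i$ have the same far end for at most a proportion $10/s$ of the twists. Indeed, these counts have means about $n/s^2$, and they change by $O(1)$ when two values of $\tau_1$ are swapped. Since $s\geq10^4$, we deduce:
\begin{itemize}
\item[$(\ast)$] Given at most four half-edges at a cylinder, and at most ten forbidden vertices, at least $3/4$ of the twists give far ends that are distinct and not forbidden.
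\end{itemize}

Let $\varphi$ be a function on the edges whose sum along the cycle through $e$ is zero for every choice of twists. We must show that $\varphi$ is a coboundary. Let $S_0$ be the set of endpoints of $e$, and let $\Omega$ be the set of the other vertices. Write $x^-$ and $x^+$ for the continuations before and after an edge $x$.

\emph{Edges between distinct vertices of $\Omega$.} By $(\ast)$, we can twist $S_0$ so that $e^-ee^+$ runs from $U\in\Omega$ to $U'\in\Omega$, where $U\neq U'$ avoid any three given vertices. Any simple path from $U'$ to $U$ in $\Omega$ can be joined to $e^-ee^+$ by twisting its vertices. So $\varphi$ has the same sum on all such paths.

For each other vertex $V\in\Omega$, fix edges $y_V$ from $U'$ to $V$ and $y_V'$ from $V$ to $U$. If $x$ runs from $V$ to $V'\neq V$, then comparing the paths $y_Vxy'_{V'}$ and $y_{V'}y'_{V'}$ gives $\varphi(x)=\varphi(y_{V'})-\varphi(y_V)$. Hence $\varphi$ sums to zero on every directed cycle through two or three distinct vertices of $\Omega$. Subtracting a coboundary, we may assume that $\varphi=0$ on all edges between distinct vertices of $\Omega$.

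\emph{Segments.} Suppose that a set $S\supset S_0$ has been twisted so that $e^-ee^+$ has distinct ends outside $S$. Closing it up with one edge shows that $\varphi$ sums to zero on it. Suppose that a second path, compatible with these twists, has its inner vertices in $S$ and its ends outside $S$, and that the four ends are distinct. Joining the two paths with two edges shows that $\varphi$ sums to zero on the second path as well.

\emph{Edges between $\Omega$ and $C_i\in S_0$.} Let $x$ run from $\Omega$ to $C_i$. Apply the previous paragraph to the path $xx^+$. By $(\ast)$, we have $\varphi(x)+\varphi(y)=0$ for at least $3/4$ of the edges $y$ leaving $C_i$. Any two such $x$ share a $y$, so $\varphi(x)$ is a constant $c_i$. Considering $y^-y$ in the same way gives $\varphi(y)=-c_i$ for every $y$ from $C_i$ to $\Omega$. Subtracting another coboundary, we may assume that $c_i=0$.

\emph{The remaining edges.} For any edge $x$, let $S$ consist of $S_0$ and the endpoints of $x$. By $(\ast)$, we can twist $S$ so that $\varphi$ sums to zero on $x^-xx^+$, with the far ends of $x^\pm$ outside $S$. We already know that $\varphi(x^\pm)=0$. So $\varphi(x)=0$.
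\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:irr}]
Apply Proposition~\ref{prop:prescribe} to $\tau_1$, with $e\notin Y$, for each itinerary $(C_i)$ and for $q=1,2$. With the stated probability, Lemma~\ref{lem:span} holds and, for each $i\geq1$, some $\sigma^{k_i}\tau$ consists of $q\in\{1,2\}$ fixed points in $C_i$ and one further cycle.

Let $z=\sum_jz_j\bar\eta_j$, and put $\hat z=\frac1n\sum_ja_jz_j$. By \eqref{eq:cross}, $N_{k_i}z$ is a non-zero constant times $(z_i-\hat z)u$, where $u$ is the sum of the classes $\bar\gamma_B$ of the fixed points. Also $Nu=-(q/a_i)\bar\eta_i$. Hence
\begin{equation}\label{eq:NN}
NN_{k_i}z=\kappa_i(z_i-\hat z)\,\bar\eta_i,\qquad\kappa_i\neq0.
\end{equation}

Let $V\subset H\otimes\C$ be a $\mathfrak g$-invariant subspace containing some such $z\neq0$. The $z_j$ are not all equal, so $z_i\neq\hat z$ for some $i\geq1$. By \eqref{eq:NN}, $\bar\eta_i\in V$. Applying \eqref{eq:NN} to $z=\bar\eta_i$ gives $\bar\eta_j\in V$ for all $j\geq1$, and so $\bar\eta_0\in V$ too. By \eqref{eq:cross}, $N_k\bar\eta_0=\bar\gamma_{B_k}/|B_k|$. Lemma~\ref{lem:span} now gives $V=H\otimes\C$.

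Finally, let $V$ be any invariant subspace. If $NV\neq0$ then we have just shown that $V$ is everything. Suppose that $NV=0$. For real $y$, we have $\ip y{Ny}=\sum_j\ip y{\bar\eta_j}^2/a_j$, so the kernel of $N$ is orthogonal to every $\bar\eta_j$. The invariant subspace $V^\perp$ therefore contains all of the $\bar\eta_j$. So it is everything, and $V=0$.
\end{proof}

\section{Arithmeticity}\label{sec:arith}

It remains to establish property (H).

\begin{proposition}\label{prop:H}
Let $\sigma$ be $s$-balanced and let $\tau$ be uniform. With probability $1-O(n^{5-s})$, the pair $(\sigma,\tau)$ is either disconnected or satisfies \textup{(H)}.
\end{proposition}

We use the notation of Subsection~\ref{subsec:prescribe}, with the itinerary $(C_1,\dots,C_s)$. The probabilistic estimates below hold for both $q=1$ and $q=2$, and we use the value that matches the sign of $\tau$. The $q$ cycles of a candidate that lie in $Y$ are its \emph{short cycles}. Number the squares of $C_i$ cyclically, and give $C_i$ the metric $\|(x-x')/a_i\|$, where $\|\cdot\|$ is the distance to the nearest integer. Put $\varepsilon=n^{-1/(100s)}$.

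\subsection{Two compatible directions}

\begin{lemma}\label{lem:two}
With probability $1-O(n^{5-s})$, there are successful candidates $k$ and $l$ such that:
\begin{enumerate}
\item $n$ divides $l-k$, and $|l-k|\leq n^{2.9}$;
\item $\|(l-k)/a_i\|\leq\varepsilon$ for every $i$;
\item in every cylinder, each point of a short cycle of $k$ is at distance more than $\varepsilon$ from each point of a short cycle of $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Partition $\mathcal K$ into \emph{cells} according to the values of $k\bmod n$, of $\lfloor k/n^{2.9}\rfloor$, and of $\lfloor\{k/a_i\}/\varepsilon\rfloor$ for each $i$. There are $O(Mn^{-1.9}\varepsilon^{-s})=O(Mn^{-1.89})$ cells. Two elements of a cell satisfy (1) and (2), and they give distinct powers of $\sigma$. Fix $O(1/\varepsilon)$ arcs of length $O(\varepsilon)$ such that every ball of radius $\varepsilon$ in every cylinder lies in one of them.

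Fix a cell of size $W$ and an arc $J$. We have $0<|n-sa_i|\leq sn^{1/100}$, so $\gcd(n,a_i)\leq sn^{1/100}$. Hence each residue modulo $a_i$ occurs $O(n^{0.91})$ times in the cell. A uniform permutation has a cycle of length $s$ meeting $J$ with probability $O(\varepsilon)$. Apply Lemma~\ref{lem:short} to this event, with $\nu$ uniform on the cell and $a(x)=cWn^{-0.91}$. The number of $k$ in the cell for which $\sigma^k\tau$ has such a cycle deviates from its mean by $O_p(n^{1.41})$ in $L^p$. So, except with negligible probability, there are $O(\varepsilon W+n^{1.45})$ candidates in the cell with a short cycle meeting $J$.

This set of candidates is determined by $\tau|_Y$. By \eqref{eq:far} and Lemma~\ref{lem:upper}, except with negligible probability it contains
\begin{equation}\label{eq:cell}
O\big(\varepsilon^{-1/2}(\varepsilon W/n+n^{0.45})\big)
\end{equation}
successful candidates. By a union bound, we may assume this for all cells and all arcs.

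Suppose that no cell contains two successful candidates satisfying (3). In a cell that contains a successful candidate $k$, every successful candidate then has a short cycle meeting one of at most $2s$ arcs determined by $k$. Summing \eqref{eq:cell} over the cells, the total number of successful candidates is
\[
O\big(\varepsilon^{1/2}M/n+\varepsilon^{-1/2}Mn^{-1.44}\big).
\]
This is incompatible with the conclusion of Proposition~\ref{prop:prescribe}.
\end{proof}

Let $k$ and $l$ be as in the lemma. Let $u$ be the sum of the classes $\bar\gamma_B$ over the short cycles of $k$, and define $u'$ in the same way for $l$.

\begin{lemma}\label{lem:orth}
We have $\ip u{u'}=0$.
\end{lemma}

\begin{proof}
Let $\gamma$ and $\gamma'$ be the curves of short cycles of $k$ and $l$, leaving $C_i$ through the squares $x_i$ and $x_i'$. Their algebraic intersection number inside $C_i$ is
\[
\Big\lfloor\frac{x_i'-x_i-(l-k)}{a_i}\Big\rfloor-\Big\lfloor\frac{x_i'-x_i}{a_i}\Big\rfloor .
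\]
By (2) and (3), the fractional parts of the two arguments differ by at most $\varepsilon$. So this number is $-(l-k)/a_i+O(\varepsilon)$. By \eqref{eq:pair},
\[
\ip{\bar\gamma}{\bar\gamma'}=\ip\gamma{\gamma'}+\frac{s^2(l-k)}n=-(l-k)Q+O(\varepsilon),
\]
where
\[
Q=\sum_i\frac1{a_i}-\frac{s^2}n=\sum_i\frac{(1-sa_i/n)^2}{a_i}=O(n^{-2.98}).
\]
By (1), $\ip{\bar\gamma}{\bar\gamma'}$ is an integer and has size $o(1)$. So it is zero.
\end{proof}

\begin{lemma}\label{lem:distinct}
Except with negligible probability, $u\neq u'$.
\end{lemma}

\begin{proof}
Let $F$ be the function on the horizontal sides of the squares that is $1$ on the sides crossed by the short cycles of $k$, is $-1$ on those crossed by the short cycles of $l$, and is $0$ elsewhere. Suppose that $u=u'$. The difference of the two multicurves has horizontal holonomy, so it is homologous to a multiple of $\sum\eta_j$. It therefore has zero intersection with every closed path of horizontal sides. Hence $F$ is the coboundary of a function $\psi$ on the vertices of the squares.

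Label each horizontal side by the value of $\psi$ at its left endpoint. Along the top or bottom of any cylinder, the label changes at most four times. By (3), the top of $C_1$ contains two arcs, each with at least $c\varepsilon n$ sides, on which the label takes two different constant values. Let $E$ be the set of squares whose top side has the first value. Then $E$ and $\tau(E)$ are both unions of $O(1)$ arcs, and $c\varepsilon n\leq|E|\leq n-c\varepsilon n$. There are $n^{O(1)}$ pairs of such sets. The probability that $\tau$ maps a given one onto another is at most $\binom n{|E|}^{-1}$, so the total probability is negligible.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Proposition~\ref{prop:H}]
The long cycle of $\sigma^k\tau$ has class $-u$. If $q=1$, put $v=0$. If $q=2$, let $v$ be the difference of the two short classes. From the formula for $N_k$, the multitwist in the direction $(k,1)$ acts as
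\[
m=T_u^\lambda T_v^\mu,\qquad\lambda=\ord(\sigma^k\tau)\Big(\frac1{qs}+\frac1{n-qs}\Big),
\]
for some $\mu\in\Q$. The value of $\lambda$ is the same for $l$.

By \eqref{eq:cross}, $v$ is orthogonal to every $\bar\eta_j$, while
\[
\ip{\bar\eta_j}u=\ip{\bar\eta_j}{u'}=q(1-sa_j/n)\neq0.
\]
Let $t=I+MN\in\Gamma$ and $e=MNu=MNu'$. Then $tv=v$, $tu=u+e$, $tu'=u'+e$, and $\ip ue=\ip{u'}e>0$. Therefore
\[
tmt^{-1}m^{-1}=T_{u+e}^\lambda T_u^{-\lambda}\in\Gamma,
\]
and the same holds with $u'$ in place of $u$. Together with Lemmas~\ref{lem:orth} and~\ref{lem:distinct}, this is (H).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:reduce} to the set of connected pairs that fail (I), with $\calS$ pointed, and to the set of connected pairs that fail (H), with $\calS$ not pointed. By Propositions~\ref{prop:irr} and~\ref{prop:H}, used for $s$ and $s+1$, in both cases $\PP(\calB\mid\sigma\in\calS)=O(n^{5-s})$.

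By Lemma~\ref{lem:criterion}, the probability that $X$ is connected and $\Gamma(X)$ is not arithmetic is thus $O(n^{11-s})$ in case (1), and $O(n^{-1/2})$ in case (2). In case (1), $X$ is always connected, and $s$ may be taken as large as we like. In case (2), $X$ is disconnected with probability $O(1/n)$.
\end{proof}

\section{Minimal $[1,1]$-origamis}\label{sec:count}

Let $n=2g-1$ and $\sigma_0=(1,2,\dots,n)$. Each minimal $[1,1]$-origami has the form $(\sigma_0,\tau)$ for at least one and at most $n$ permutations $\tau$. So Theorem~\ref{thm:minimal} follows from Theorem~\ref{thm:main}(1) and the next proposition.

\begin{proposition}\label{prop:count}
There is a constant $A_0$ such that, for large odd $n$, at least $n!/n^{A_0}$ permutations $\tau$ make $(\sigma_0,\tau)$ a minimal $[1,1]$-origami.
\end{proposition}

\subsection{Inserting blocks}

Describe $(\sigma_0,\tau)$ by its top word $1,\dots,n$, written above its bottom word $\tau^{-1}(1),\dots,\tau^{-1}(n)$. Let $\rho$ be the cyclic order of the bottom word. The commutator is an $n$-cycle if and only if $\rho^{-1}\sigma_0$ is, and we then call the origami \emph{minimal}.

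Insert new letters $\alpha\beta$ after a letter $x$ of the top word, and $\beta\alpha$ after a letter $y$ of the bottom word. In the cycle $\rho^{-1}\sigma_0$, this inserts $\beta$ after $x$ and $\alpha$ before $y$. So minimality is preserved. Blocks of this kind are the basis of the constructions in \cite{AMN,AFJM}. Similarly, inserting $\alpha\beta\gamma\delta$ on the top and $\beta\delta\alpha\gamma$ on the bottom inserts $\delta$ after $x$ and $\gamma,\beta,\alpha$ before $y$. We obtain three operations on minimal origamis with one horizontal cylinder.
\begin{enumerate}
\item[(a)] Append the two-letter block to both words. This adds two squares and one cycle of $\tau$.
\item[(b)] Append the four-letter block to both words. This adds four squares and one cycle of $\tau$.
\item[(c)] Choose adjacent columns whose top letters $x,x'$ lie in different cycles of $\tau$, and make the replacement
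\[
\begin{pmatrix}x&x'\\y&y'\end{pmatrix}\longmapsto\begin{pmatrix}x&x'&\alpha&\beta\\\beta&\alpha&y&y'\end{pmatrix}.
\]
Now $\tau$ sends $y\mapsto\alpha\mapsto x'$ and $y'\mapsto\beta\mapsto x$. This adds two squares and merges two cycles. It is possible whenever $\tau$ has more than one cycle.
\end{enumerate}
Each operation is at most $n$-to-one.

\begin{proof}[Proof of Proposition~\ref{prop:count}]
For odd $n$, a product of two random $n$-cycles is an $n$-cycle with probability $2/(n+1)$, by Boccara \cite{Boc}. This is therefore the probability that $(\sigma_0,\tau)$ is minimal. Start with $n-4$ squares, and apply either (b) once or (a) twice, so that $\tau$ becomes even. Let $\calB$ be the invariant set of pairs of even permutations whose commutator is an $n$-cycle. We have shown that $\PP(\calB\mid\sigma\text{ is an $n$-cycle})\geq n^{-5}$.

Take $s=10^4$ and $\calS$ not pointed. By Proposition~\ref{prop:reduce}, $\PP(\calB\mid\sigma\in\calS)\geq cn^{-11}$. By Proposition~\ref{prop:prescribe} with $q=0$, for most of these pairs some $\sigma^k\tau$ with $k\in\mathcal K$ is an $n$-cycle. Replace $(\sigma,\tau)$ by $(\sigma^k\tau,\sigma)$. Since $|\mathcal K|$ and $1/\PP(\sigma\in\calS)$ are $n^{O(1)}$, we find that at least $n!/n^{O(1)}$ permutations $\tau$ make $(\sigma_0,\tau)$ minimal and have at most $s+1$ cycles.

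Apply this with $n-2s-4$ squares. Using (c), we make $\tau$ a single cycle by adding at most $2s$ squares. An even number of squares, at least four, remains to be added. Applying (a) or (b) followed by (c) adds four or six squares and keeps $\tau$ a single cycle. So we reach $n$ squares after a bounded number of operations, losing only a factor of $n^{O(1)}$.
\end{proof}

This completes the proof of Theorem~\ref{thm:minimal}.

\subsection{Open questions}

The criterion of Singh-Venkataramana gives no useful bound on the index, and our estimates say nothing about individual origamis. We therefore ask the following.

\begin{question}
What is the index of $\Gamma(X)$ in $\Sp(H_1^{(0)}(X,\Z))$ for a typical minimal $[1,1]$-origami?
\end{question}

\begin{question}
Is there a minimal $[1,1]$-origami whose Kontsevich-Zorich monodromy is thin in $\Sp(H_1^{(0)}(X,\Z))$?
\end{question}

\end{document}
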